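# Smooth Compactifications and the Class of the Diagonal

Claude

*Autonomous unpublished manuscript*

Let $k$ be a field, and $B$ a dg category over $k$ of finite type, i.e. homotopically finitely presented. All dg categories are taken up to Morita equivalence. A *smooth compactification* of $B$ is a smooth proper dg category $D$ together with an equivalence $D/K\simeq B$, where $K$ is a thick subcategory generated by one object and the quotient is idempotent completed. M. Kontsevich conjectured that the following always holds:

(0.1) $B$ has a smooth compactification.

A. Efimov proved (0.1) for bounded derived categories of coherent sheaves in characteristic zero [4], and later found a counterexample by means of an obstruction in cyclic homology [5]. This leaves the problem of determining the exact obstruction. Consider the a priori weaker condition:

(0.2) $B$ is obtained from smooth proper dg categories by finitely many homotopy pushouts.

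Two functors $G,G':A\to B$ transport the diagonal bimodule $\Delta_A$ to a $B$-bimodule $\langle G,G'\rangle$, see (1.2). If $A$ is smooth, it has a class $[G,G']$ in the Grothendieck group of perfect bimodules. So we can also ask for a decomposition of the diagonal in the manner of Bloch and Srinivas [2]:

(0.3) $[\Delta_B]=[G,G']$ for some smooth proper $A$ and some $G,G':A\to B$.

We can moreover prescribe the building blocks of the compactification. Let $\mathcal S$ be a class of smooth proper dg categories with at least one nonzero member. An *$\mathcal S$-tower* is a smooth proper dg category having a finite semiorthogonal decomposition with all components in $\mathcal S$. Let $N_{\mathcal S}(B)$ be the group generated by the $[G,G']$ with source in $\mathcal S$.

**0.4. Theorem.** *Over any field, the conditions (0.1), (0.2) and (0.3) are equivalent. More precisely, $B$ has a smooth compactification which is an $\mathcal S$-tower if and only if $[\Delta_B]\in N_{\mathcal S}(B)$.*

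The closest earlier result is Efimov's dg version [6] of Wall's finiteness obstruction [17]. It treats the case $\mathcal S=\{k\}$, where the towers are the proper categories with a full exceptional collection. In (0.4) no exceptional object need be available.

Let $U(A)$ denote the noncommutative Chow motive of a smooth proper $A$, with integer coefficients [13]. We call $A$ a *phantom* if $U(A)=0$. Nonzero phantoms exist by [7], see also [8]. For proper $B$, Theorem 0.4 gives

**0.5. Theorem.** *A smooth proper $B$ is an admissible subcategory of an $\mathcal S$-tower if and only if $U(B)$ is a direct summand of a finite sum of motives of members of $\mathcal S$. In particular, every phantom is an admissible subcategory of a category glued from copies of any given nonzero phantom.*

Thus a nonzero class of smooth proper categories which is stable under gluing and under admissible subcategories is determined by the motives of its members.

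Two things are not achieved here. We do not verify (0.3) for arbitrary varieties in positive characteristic. We also have no control over the orthogonal complement in (0.5). So the method does not decide whether a variety with a full exceptional collection is rationally connected, as is suggested in [10].

Sect. 1 computes the class of the diagonal of a pushout and of a gluing, which gives (0.1) $\Rightarrow$ (0.2) $\Rightarrow$ (0.3). Sect. 2 proves the converse by adapting Mather's mapping torus argument [11].

## 1. Bimodules and gluing

**1.1.** *Conventions.* Let $\mathrm{Cat}$ be the $\infty$-category of small dg categories over $k$ up to Morita equivalence. We represent its objects by idempotent complete pretriangulated categories, and call them categories. Thus $k$ stands for the category of perfect complexes over $k$. Functors are $k$-linear and exact, and all constructions are derived. A set of objects *generates* a category if no proper thick subcategory contains it.

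We use the following facts.

(a) $\mathrm{Cat}$ is cocomplete and closed symmetric monoidal, with internal Hom denoted by $\mathrm{Fun}$. Morphism complexes commute with filtered colimits of categories. If $A$ is smooth and proper, then $\mathrm{Fun}(A,C)=A^{op}\otimes C$ for every $C$. A functor between smooth proper categories has both adjoints. See [1], [15], [16].

(b) Finite type means compact in $\mathrm{Cat}$. A smooth proper category is of finite type. A category of finite type is smooth and is generated by one object. See [16].

(c) The cofiber of a functor $K\to D$ in $\mathrm{Cat}$ is the idempotent completion of the Verdier quotient of $D$ by the thick subcategory generated by the image. See [1], [3].

(d) (Thomason [14].) Let $\mathcal D$ be a strictly full triangulated subcategory of an essentially small triangulated category $\mathcal T$. Assume it is dense, i.e. every object of $\mathcal T$ is a direct summand of an object of $\mathcal D$. Then $\mathcal D$ contains every object whose class in $K_0(\mathcal T)$ vanishes.

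Let $A\in\mathcal S$. We say that $G:A\to C$ is *null* if its class in $K_0(\mathrm{Fun}(A,C))$ is zero. This property is preserved by shifts and by composition with any functor $C\to C'$.

Fix a nonzero $A_*\in\mathcal S$ and a nonzero object $a\in A_*$, and put
$$h=\mathrm{Hom}(a,-)\oplus \mathrm{Hom}(a,-)[1]:A_*\to k,\qquad V=\mathrm{Hom}(h,h).$$
The complex $V$ has nonzero finite dimensional cohomology. For $x,y\in C$, the functors $x\otimes h$ and $y\otimes h$ from $A_*$ to $C$ are null, and (a) gives
$$\mathrm{Hom}(x\otimes h,\,y\otimes h)=\mathrm{Hom}_C(x,y)\otimes V. \tag{1.1.1}$$

**1.2.** *Bimodules.* A $B$-bimodule is a functor $M$ from $B^{op}\otimes B$ to complexes. The diagonal is $\Delta_B(x,y)=\mathrm{Hom}_B(x,y)$.

For $G,G':A\to B$, the restriction $M\mapsto M(G-,G'-)$ has a left adjoint. We define $\langle G,G'\rangle$ to be its value on $\Delta_A$. Explicitly,
$$\langle G,G'\rangle(x,y)=\mathrm{Hom}_B(x,G-)\otimes_A\mathrm{Hom}_B(G'-,y).$$
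It is exact in $G$ and in $G'$, and it is perfect if $A$ is smooth. For $A=k$ we get bimodules $\langle x,y\rangle$ with $x,y\in B$, and these generate the perfect bimodules.

For $\varphi,\psi:B\to T$, let $\mathrm{Hom}_T(\varphi-,\psi-)$ denote the restriction of $\Delta_T$. By adjunction,
$$\mathrm{Hom}\big(\langle G,G'\rangle,\ \mathrm{Hom}_T(\varphi-,\psi-)\big)=\mathrm{Hom}(\varphi G,\psi G'), \tag{1.2.1}$$
where the right side is the complex of natural transformations. Every bimodule $M$ has the form $\mathrm{Hom}_T(\varphi-,\psi-)$. Indeed, we can take for $T$ the thick subcategory of right $B$-modules generated by the representable ones and the $M(-,y)$.

Extension of scalars along $\varphi:B\to C$ sends $\langle G,G'\rangle$ to $\langle\varphi G,\varphi G'\rangle$. In particular, it sends $\Delta_B$ to $\langle\varphi,\varphi\rangle$, and $N_{\mathcal S}(B)$ into $N_{\mathcal S}(C)$.

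Let $B=B_1\sqcup_{B_0}B_2$ with canonical functors $u_i:B_i\to B$. Since $\mathrm{Fun}(-,T)$ turns pushouts into pullbacks, (1.2.1) shows that $\Delta_B$ is the pushout of the $\langle u_i,u_i\rangle$. So for smooth $B_i$ we obtain
$$[\Delta_B]=[u_1,u_1]+[u_2,u_2]-[u_0,u_0]. \tag{1.2.2}$$

If $q:D\to B$ is a smooth compactification and $x$ generates its kernel, then $B$ is the pushout of $0\leftarrow k\xrightarrow{x}D$ by (c). Hence
$$[\Delta_B]=[q,q]. \tag{1.2.3}$$

**1.3.** *Gluing.* Let $I$ be the category of perfect modules over the quiver $s_0\to s_1$. For a functor $N:A\to D$, put
$$D_N=D\sqcup_A(A\otimes I),$$
where $A\to A\otimes I$ is given by $s_0$. There are functors $i:D\to D_N$ and $E:A\to D_N$, and a transformation $iN\to E$. By construction,

(1.3.1) a functor $D_N\to T$ amounts to functors $\varphi:D\to T$ and $E':A\to T$ together with a transformation $\varphi N\to E'$.

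This is the usual gluing of $D$ and $A$ along $N$. The functors $i,E$ are fully faithful, their images generate, and
$$\mathrm{Hom}(ix,Ey)=\mathrm{Hom}_D(x,Ny),\qquad \mathrm{Hom}(Ey,ix)=0.$$
If $A$ and $D$ are smooth and proper, so is $D_N$. Conversely, every two-term semiorthogonal decomposition of a smooth proper category has this form. See [9], [12]. So the $\mathcal S$-towers are the categories obtained from $0$ by finitely many gluings with $A\in\mathcal S$.

The standard resolution of the diagonal of a quiver gives $[\Delta_I]=[s_0,s_0]+[s_1,s_1]-[s_0,s_1]$. Tensoring with $\Delta_A$ and using (1.2.2), we get
$$[\Delta_{D_N}]=[i,i]+[E,E]-[iN,E]. \tag{1.3.2}$$

**1.4. Proposition.** *Let $B$ be of finite type. Then $N_{\mathcal S}(B)$ is the set of the classes $[F,F]$, where $F$ runs over the functors from $\mathcal S$-towers to $B$. Each such class is represented by an $F$ whose image generates $B$.*

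*Proof.* Let $\Sigma$ be the set of these classes. By (1.3.2) and induction, $[\Delta_D]\in N_{\mathcal S}(D)$ for every tower $D$. Hence $\Sigma\subset N_{\mathcal S}(B)$. An orthogonal sum of towers is a tower, so $\Sigma$ is stable under addition.

Let $G,G':A\to B$ with $A\in\mathcal S$, and let $m\in\mathbb Z$. Let $N:A\to A$ be the tensor product with a perfect complex of Euler characteristic $m$. By (1.3.1), the zero transformation $GN\to G'$ defines a functor $A_N\to B$. Then (1.3.2) shows
$$[G,G]+[G',G']-m[G,G']\in\Sigma .$$
Taking $G=G'$, we see that $\Sigma$ contains all integral multiples of $[G,G]$, for every $G$. Therefore it contains all integral multiples of $[G,G']$, and $\Sigma=N_{\mathcal S}(B)$.

For the last assertion, let $g$ generate $B$. Add to the tower an orthogonal copy of $A_*$, mapped to $B$ by $g\otimes h$. This functor is null, so the class does not change. Its value on $a$ has $g$ as a direct summand.

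**1.5.** *Proof of* (0.1) $\Rightarrow$ (0.2) $\Rightarrow$ (0.3). The first implication was noted before (1.2.3).

For the second, let $\mathcal S$ consist of all smooth proper categories. The property $[\Delta_B]\in N_{\mathcal S}(B)$ holds for $B\in\mathcal S$, and passes to pushouts by (1.2.2). It implies (0.3) by (1.4).

For any $\mathcal S$, the "only if" part of (0.4) follows from (1.2.3) and (1.4).

## 2. Cells and mapping tori

**2.1.** *Cells.* Let $A\in\mathcal S$, let $G,G':A\to C$ be null functors, and let $c:G\to G'$ be a transformation. There is a category $C/c$ under $C$ such that

(2.1.1) a functor $C/c\to T$ amounts to a functor $\varphi:C\to T$ together with a nullhomotopy of $\varphi(c)$.

Indeed, $c$ defines a functor $A\otimes I\to C$. We take its pushout along $A\otimes I\to A\otimes(k\times k)$, where $s_0,s_1$ go to the two generators of $k\times k$ and the arrow goes to zero.

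We say that $C\to C/c$ *attaches a cell*. A pushout of such a functor again attaches a cell. The image of $C$ generates $C/c$, because (2.1.1) shows that the identity of $C/c$ factors through the thick subcategory generated by this image.

Fix an $\mathcal S$-tower $D_0$. Let $\mathcal F$ be the full subcategory of $\mathrm{Cat}_{D_0/}$ consisting of the categories obtained from $D_0$ by attaching finitely many cells. It is essentially small.

**2.2. Proposition.** *Every $C\in\mathcal F$ has a smooth compactification which is an $\mathcal S$-tower.*

*Proof.* This is clear for $D_0$. Assume that $q:D\to C=D/K$ is such a compactification, and let $c:G\to G'$ be as in (2.1).

The tensor product preserves cofibers. So by (a) and (c), $\mathrm{Fun}(A,C)$ is the idempotent completion of a Verdier quotient of $\mathrm{Fun}(A,D)$. Since $G$ and $G'$ are null, they belong to the Verdier quotient by (d). Writing $c$ as a fraction, we find a transformation $\tilde c:\tilde G\to\tilde G'$ in $\mathrm{Fun}(A,D)$ whose image is isomorphic to $c$.

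Let $N=\mathrm{Cone}(\tilde c)$, and consider the tower $D_N$. Let $\theta$ be the composition
$$i\tilde G'\to iN\to E.$$
Let $K'\subset D_N$ be generated by $i(K)$ and the cone of $\theta$ evaluated at a generator of $A$. Then $K'$ is generated by one object.

By (1.3.1), a functor $D_N/K'\to T$ amounts to functors $\varphi:C\to T$ and $E':A\to T$, together with a transformation $\varphi\,\mathrm{Cone}(c)\to E'$ whose restriction to $\varphi G'$ is invertible. We use this restriction to identify $E'$ with $\varphi G'$. The remaining datum is then an extension of the identity of $\varphi G'$ to $\varphi\,\mathrm{Cone}(c)$. By the fiber sequence
$$\mathrm{Hom}(\varphi\,\mathrm{Cone}(c),\varphi G')\to\mathrm{Hom}(\varphi G',\varphi G')\to\mathrm{Hom}(\varphi G,\varphi G'),$$
the space of such extensions is the space of nullhomotopies of $\varphi(c)$. Thus $D_N/K'\simeq C/c$, and the assertion follows by induction on the number of cells.

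**2.3. Lemma.** *The subcategory $\mathcal F$ is stable under finite colimits in $\mathrm{Cat}_{D_0/}$.*

*Proof.* It contains the initial object. It is stable under binary coproducts, because cells can be pushed out.

We claim that for $C\in\mathcal F$ the codiagonal $C\sqcup_{D_0}C\to C$ is a finite composition of cell attachments. This is trivial for $D_0$. Assume it for $C$, and let $C'=C/c$. The codiagonal of $C'$ is the composition
$$C'\sqcup_{D_0}C'\to C'\sqcup_CC'\to C'.$$
The first functor is a pushout of the codiagonal of $C$. In the middle category, $c$ has two universal nullhomotopies, and their difference is a transformation $c':G[1]\to G'$ between null functors. Identifying the two nullhomotopies is the same as giving a nullhomotopy of $c'$. So the second functor attaches one cell, and the claim follows.

Finally, for $C_1\leftarrow C\to C_2$ in $\mathcal F$, the functor $C_1\sqcup_{D_0}C_2\to C_1\sqcup_CC_2$ is a pushout of the codiagonal of $C$. Hence $C_1\sqcup_CC_2\in\mathcal F$.

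**2.4. Proposition.** *Let $B$ be of finite type, and let $F:D_0\to B$ be a functor whose image generates. Then $B$ is a retract of an object of $\mathcal F$ in $\mathrm{Cat}_{D_0/}$.*

*Proof.* By (2.3) the $\infty$-category $\mathcal F_{/B}$ has finite colimits, and hence is filtered. Put
$$B_\infty=\operatorname*{colim}_{C\in\mathcal F_{/B}}C.$$
We show that $B_\infty\to B$ is an equivalence.

Both categories are generated by the image of $D_0$. For $x,y\in D_0$, let $\Phi_C(x,y)$ be the fiber of
$$\mathrm{Hom}_C(x,y)\to\mathrm{Hom}_B(Fx,Fy),$$
where $x,y$ also denote their images in $C$. It is enough to prove that $\operatorname{colim}_C\Phi_C(x,y)$ is acyclic. Since $V\ne0$, we may check this after tensoring with $V$. Since $y$ can be shifted, it suffices to consider $H^0$.

By (1.1.1), an element of $H^0(\Phi_C(x,y)\otimes V)$ is represented by a transformation $c:x\otimes h\to y\otimes h$ in $C$, together with a nullhomotopy $\eta$ of its image in $B$. By (2.1.1), $\eta$ extends $C\to B$ to $C/c\to B$, and this extension sends the universal nullhomotopy to $\eta$. So the element vanishes in $H^0(\Phi_{C/c}(x,y)\otimes V)$. This proves $B_\infty\simeq B$.

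Since $B$ and $D_0$ are compact in $\mathrm{Cat}$, the object $B$ is compact in $\mathrm{Cat}_{D_0/}$. Therefore its identity factors through some $C\in\mathcal F$.

**2.5. Theorem.** *With the assumptions of (2.4), suppose $[F,F]=[\Delta_B]$. Then $B\in\mathcal F$.*

*Proof.* By (2.4) we have $C\in\mathcal F$ and functors $s:B\to C$, $r:C\to B$ under $D_0$ with $rs\simeq \mathrm{id}$. Let $B^\circ$ be the coequalizer of $sr$ and $\mathrm{id}_C$ in $\mathrm{Cat}_{D_0/}$. By (2.3),
$$B^\circ\in\mathcal F. \tag{2.5.1}$$

As in [11], $B^\circ$ is also the coequalizer of $rs$ and $\mathrm{id}_B$. Indeed, both coequalizers classify pairs of functors $\varphi:B\to T$, $\psi:C\to T$ under $D_0$, with equivalences $\varphi r\simeq\psi$ and $\psi s\simeq\varphi$ under $D_0$. Since $rs\simeq\mathrm{id}$, a functor $B^\circ\to T$ amounts to a functor $\varphi:B\to T$, an automorphism $\alpha$ of $\varphi$, and a homotopy between $\alpha F$ and the identity of $\varphi F$.

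Here the invertibility of $\alpha$ is automatic. The objects on which an endomorphism of $\varphi$ is invertible form a thick subcategory, and this subcategory contains the image of $F$. So, replacing $\alpha$ by $\alpha-\mathrm{id}$, the data besides $\varphi$ become a point in the fiber over zero of
$$\mathrm{Hom}(\varphi,\varphi)\to\mathrm{Hom}(\varphi F,\varphi F).$$

Let $L$ be the cone of the canonical morphism $\langle F,F\rangle\to\Delta_B$. By (1.2.1) we conclude that

(2.5.2) a functor $B^\circ\to T$ amounts to a functor $\varphi:B\to T$ together with a morphism of bimodules $L\to\mathrm{Hom}_T(\varphi-,\varphi-)$.

The bimodule $L$ is perfect, and its class is zero by hypothesis. Let $\mathcal D$ be the triangulated category generated, without taking summands, by the $\langle G,G'\rangle$ with $G,G'$ null. It contains
$$\langle x\otimes h,\,y\otimes h\rangle=\langle x,y\rangle\otimes V^\vee$$
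for all $x,y\in B$. Hence it is dense among the perfect bimodules, and $L\in\mathcal D$ by (d). So there is a filtration
$$0=L_0\to L_1\to\dots\to L_m=L,\qquad L_j/L_{j-1}\simeq\langle G_j,G'_j\rangle,$$
with $G_j,G'_j$ null.

We construct inductively $C_j\in\mathcal F$ classifying the pairs consisting of $\varphi:B\to T$ and a morphism
$$L/L_j\to\mathrm{Hom}_T(\varphi-,\varphi-).$$
By (2.5.1) and (2.5.2), we can take $C_0=B^\circ$. Suppose $C_{j-1}$ is constructed, with universal functor $\varphi$. Restrict the universal morphism to $L_j/L_{j-1}$. By (1.2.1) this gives a transformation $c_j:\varphi G_j\to\varphi G'_j$ between null functors. A nullhomotopy of $c_j$ is the same as a factorization of the universal morphism through $L/L_j$. So we can take $C_j=C_{j-1}/c_j$.

Since $L/L_m=0$, we have $C_m\simeq B$, and the theorem is proved.

**2.6.** *Proof of* (0.4) *and* (0.5). Assume $[\Delta_B]\in N_{\mathcal S}(B)$. By (1.4) there are an $\mathcal S$-tower $D_0$ and a functor $F:D_0\to B$ satisfying the hypotheses of (2.5). Then (2.2) gives the desired compactification. Taking for $\mathcal S$ all smooth proper categories, we get (0.3) $\Rightarrow$ (0.1). Together with (1.5), this proves (0.4).

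Now let $B$ be smooth and proper. Perfect bimodules are identified with endofunctors of $B$, and $\langle G,G'\rangle$ corresponds to the composition of $G$ with the right adjoint of $G'$. By (a), every functor from $B$ to a member of $\mathcal S$ is such a right adjoint. Morphisms of motives are by definition classes of functors in $K_0$. Hence $N_{\mathcal S}(B)$ consists of the endomorphisms of $U(B)$ which factor through a finite sum of motives of members of $\mathcal S$. So the motivic condition in (0.5) is exactly $[\Delta_B]\in N_{\mathcal S}(B)$.

If $q:D\to B$ is a smooth compactification, then $q$ has a right adjoint by (a). This adjoint is fully faithful because $q$ is a localization, and its image is admissible by (a) again.

Conversely, let $B$ be an admissible subcategory of a smooth proper $D$. Then $B$ is the quotient of $D$ by the orthogonal of $B$, which is generated by the projection of a generator of $D$. So (0.5) follows from (0.4).

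**2.7.** *Remarks.* (i) The class (0.1) is stable under finite colimits, since this is clear for (0.2). For example, let $X$ be a smooth affine variety in characteristic zero. Let $\Gamma$ be a group with a finite classifying space, acting on $X$. The perfect modules over $k[X]\rtimes\Gamma$ form the colimit of $\mathrm{Perf}(X)$ over $B\Gamma$. So they have a smooth compactification, whether or not the action extends to a projective model of $X$.

(ii) The diagonal of $k[t]$ is the cone of an endomorphism of the free bimodule of rank one, so its class vanishes. Taking for $\mathcal S$ a single nonzero phantom, we see that the affine line has a smooth compactification which is a phantom.

(iii) Let $C,C'$ be connected smooth projective curves over an algebraically closed field, with Jacobians $J,J'$. Then $\mathrm{Perf}(C)$ is admissible in a tower of copies of $\mathrm{Perf}(C')$ if and only if $J$ is a direct factor of a power of $J'$, as an unpolarized abelian variety.

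Indeed, a kernel acts on the classes of rank and degree zero through the divisorial correspondence given by its determinant. This is compatible with composition, and every homomorphism of Jacobians arises in this way. So the condition is necessary by (0.5).

If it holds, then $[\Delta_C]$ differs from a sum of classes factoring through $\mathrm{Perf}(C')$ by a class whose determinant is an exterior product of line bundles. Such a class is a combination of exterior products of line bundles and of structure sheaves of points. These factor through $k$, which is a retract of $\mathrm{Perf}(C')$. So (0.5) applies.
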